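\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\m}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rv}{\operatorname{rv}}
\newcommand{\Kan}{K_{\mathrm{an}}}

\title{Quasianalyticity and Generic Smooth Functions in $P$-minimal Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the subanalytic structure on a $p$-adic field stays $P$-minimal when a generic $C^\infty$ function is added to it. Hence a $P$-minimal structure can define nowhere analytic functions, and there is no largest $P$-minimal structure. The same method gives a $P$-minimal expansion by a transcendental entire function. The proofs rest on a criterion: an expansion by smooth functions on compact boxes is $P$-minimal if and only if it is polynomially bounded, if and only if its Poincar\'e series are rational. Such an expansion then has definable Skolem functions, satisfies Denef's preparation theorem, and is Hensel minimal.
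\end{abstract}

\section{Introduction}

Our first main result is that most smooth functions on a $p$-adic field $K$ are tame. For every $C^\infty$ function $f:\cO_K^d\to K$ outside a meagre set, the expansion of the subanalytic structure by $f$ is $P$-minimal. Such an $f$ is nowhere analytic.

The second main result is the criterion behind this. It determines exactly which expansions of $K$ by smooth functions are $P$-minimal, and shows that all of these have cell decomposition and function preparation in the classical sense. This introduction describes the background. Precise statements follow in Section~\ref{sec:overview}.

\medskip
Denef \cite{De} used cell decomposition to prove that the Poincar\'e series of semi-algebraic sets are rational. Denef and van den Dries \cite{DD} extended rationality to subanalytic sets, and Cluckers \cite{Cl} extended cell decomposition. Haskell and Macpherson \cite{HM} introduced $P$-minimality as an axiomatic setting for such results, and the subanalytic structure was shown to be $P$-minimal in \cite{DHM}. Cubides Kovacsics and Leenknegt \cite{CL} proved that in every $P$-minimal expansion of $K$, constructible functions are stable under integration and Poincar\'e series are rational.

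Classical cell decomposition is more delicate. By work of Mourgues \cite{Mo}, Darni\`ere and Halupczok \cite{DH}, and Cubides Kovacsics and Delon \cite{CD}, both it and function preparation are equivalent to the existence of definable Skolem functions. These can fail to exist over non-standard fields \cite{CN}. Hensel minimality \cite{CHR,CHRV} is a more recent framework, which has preparation built into its axioms.

The supply of examples has not kept up with the theory. To our knowledge, all published $P$-minimal expansions of a $p$-adic field are reducts of the subanalytic structure. For these, the rationality theorem of \cite{CL} already follows from \cite{DD}. One would like to know whether tameness forces analyticity, and whether there is a largest $P$-minimal structure. Cluckers and Loeser \cite[\S7.3]{CLo} also posed the problem of finding a tame expansion of henselian fields by a non-trivial entire function. We settle these three questions for $p$-adic fields.

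\medskip
Our results are modelled on the real case. Rolin, Speissegger and Wilkie \cite{RSW} proved that quasianalytic Denjoy--Carleman classes are o-minimal, and deduced that there is no largest o-minimal structure. Quantifier elimination for real quasianalytic classes is due to Rambaud \cite{Ra} and to Rolin and Servi \cite{RS}. Le Gal \cite{LG} proved that the real field with a generic restricted smooth function of one variable is o-minimal.

The known proofs do not carry over directly. The $p$-adic arguments of \cite{DD,DHM} use Weierstrass division, which is not available in a general quasianalytic class. The real arguments get finiteness in families from connected components, which are of no use in $K$. We work instead with embeddings of valued fields, in the spirit of \cite{DMM}, and with the two basic steps of Zariski's local uniformization \cite{Za}. The additional ingredient is an ultrametric telescoping argument (Lemma~\ref{lem:value}), which allows the order of these steps to be exchanged.

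To construct quasianalytic classes, we follow the scheme of Le Gal and Rolin \cite{LGR,LG}: one shows that a formal identity satisfied by the new function is satisfied by its perturbations too, and is therefore a true identity. Their tool is the algebraic independence of Taylor coefficients. Since we want to keep all analytic functions, we use the growth of these coefficients instead. Divergence serves a similar purpose in \cite{RSS}.

\medskip
The criterion is proved in Section~\ref{sec:criterion}, and the examples are constructed in Section~\ref{sec:generic}. An appendix contains two elementary results on smooth functions.

\section{Overview of main results}\label{sec:overview}

Let $K$ be a finite extension of $\Q_p$, with valuation ring $\cO_K$, uniformizer $\pi$ and residue field of size $q$. Put $|x|=q^{-\ord x}$. An expansion of the field $K$ is \emph{$P$-minimal} if, in every elementarily equivalent structure, every definable subset of the field is definable in the ring language. Definable means definable with parameters, and we regard the value group as a second sort.

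Let $F$ be a $K$-valued function on a product of $n$ open subsets of $K$. For $\alpha\in\N^n$, the divided difference $\Delta^\alpha F$ has $\alpha_i+1$ distinct arguments in place of the $i$-th variable, and is symmetric in them. It is defined by $\Delta^0F=F$ and
\begin{equation}\label{eq:rec}
\Delta^{\alpha+e_i}F(\dots,u,u',\dots)=\frac{\Delta^\alpha F(\dots,u,\dots)-\Delta^\alpha F(\dots,u',\dots)}{u-u'}.
\end{equation}
The function $F$ is \emph{smooth}, or $C^\infty$, if every $\Delta^\alpha F$ extends continuously to all tuples of arguments. On the diagonal, $\Delta^\alpha F$ then equals $\partial^\alpha F/\alpha!$.

We use the standard calculus of these functions \cite{Sch,BGN,Gl1,Gl2}. Smoothness is local, and locally analytic functions are smooth. Sums, products, composites and divided differences of smooth functions are smooth. Taylor's formula and the implicit function theorem hold, and the passage from a germ $F$ at $0$ to its Taylor series $\widehat F$ respects all these operations. The suprema of the $|\Delta^\alpha F|$ make $C^\infty(\cO_K^d)$ a complete metrizable vector space.

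A tuple $\mathbf G(X,Y)$ of $N$ germs at $0$, where $Y=(Y_1,\dots,Y_N)$, is \emph{regular} if $\mathbf G(0)=0$ and $\partial\mathbf G/\partial Y(0)$ is invertible. Its \emph{solution} is the tuple of germs $Y(X)$ with $Y(0)=0$ and $\mathbf G(X,Y(X))=0$.

\begin{defn}
A \emph{class} $\cC$ consists of $K$-algebras $\cC_n$ of smooth germs at $0\in K^n$, for $n\geq0$, which contain the coordinates and are closed under
\begin{itemize}
\item composition with tuples of germs of $\cC$ vanishing at $0$,
\item taking components of solutions of regular tuples,
\item divided differences.
\end{itemize}
It is \emph{quasianalytic} if $\widehat F\neq0$ for every non-zero $F$ in $\cC$.
\end{defn}

A class is closed under derivatives, and a germ $U$ with $U(0)\ne0$ is a unit in it. In a quasianalytic class, a monomial that divides $\widehat F$ also divides $F$. Indeed, if $X_i$ divides $\widehat F$, then $F$ vanishes on $X_i=0$, and $F/X_i$ is a divided difference with one argument set to $0$.

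Let $\cF$ be a set of smooth functions $\cO_K^n\to K$, where $n$ may vary. We extend them by zero, and write $K_\cF$ for the field $K$ expanded by these functions and by constants for its elements. The \emph{germs of $\cF$} are the germs $f_a(X)=f(a+X)$ with $f\in\cF$ and $a\in\cO_K^n$. Taking all locally analytic functions gives the subanalytic structure $\Kan$.

\begin{theorem}[Criterion for $P$-minimality]\label{thm:criterion}
The following are equivalent.
\begin{enumerate}
\item $K_\cF$ is $P$-minimal.
\item For every definable $X\subseteq\cO_K^n\times\N$, the series $\sum_m\mu(X_m)T^m$ is rational, where $\mu$ is the normalized Haar measure.
\item $K_\cF$ is polynomially bounded, in the sense that every definable function $\gamma:\N\to\N$ on the value group satisfies $\gamma(m)=O(m)$.
\item The class generated by the germs of $\cF$ is quasianalytic.
\end{enumerate}
If they hold, then $K_\cF$ has definable Skolem functions and is Hensel minimal.
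\end{theorem}

The exact form of Hensel minimality is given in Proposition~\ref{prop:hensel}. The theorem answers Question~1 of \cite{CN} positively for structures generated by smooth functions. It makes no claim about other $P$-minimal structures. By \cite[Theorem (D)]{CD}, a $P$-minimal field with definable Skolem functions has classical cell preparation, so we obtain the following.

\begin{cor}[Cell decomposition and preparation]\label{cor:prep}
Suppose that $K_\cF$ is $P$-minimal, and let $g:X\subseteq K^{n+1}\to K$ be definable. Then $X$ is a finite disjoint union of cells
\[\{(x,t)\in D\times K\mid \alpha(x)\ \square_1\ \ord(t-c(x))\ \square_2\ \beta(x),\ \ t-c(x)\in\lambda Q\},\]
on each of which $|g(x,t)|^N=|h(x)|\,|t-c(x)|^j$ for some integers $N>0$ and $j$. Here $D,\alpha,\beta,c,h$ are definable, $\lambda\in K$, the group $Q\subseteq K^\times$ has finite index, and $\square_i$ is $<$ or no condition.
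\end{cor}

The second part of the paper shows that the criterion is usually satisfied.

\begin{theorem}[Generic functions]\label{thm:generic}
Suppose that $K_\cF$ is $P$-minimal and that all but countably many members of $\cF$ are locally analytic. Let $d\geq1$. For every $f$ in a comeagre subset of $C^\infty(\cO_K^d)$, the structure $(K_\cF,f)$ is $P$-minimal, and the Taylor series of $f$ diverges at every point. In particular, this applies to $\Kan$.
\end{theorem}

\begin{cor}\label{cor:largest}
Every smooth function on $\cO_K^d$ is a difference $f_1-f_2$ of smooth functions such that $(\Kan,f_1)$ and $(\Kan,f_2)$ are $P$-minimal. Every closed subset of $\cO_K^d$ is the zero set of such a difference. There are two $P$-minimal expansions of $\Kan$ which together interpret $(\N,+,\cdot)$, so $K$ has no largest $P$-minimal expansion.
\end{cor}

\begin{theorem}[An entire function]\label{thm:entire}
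There is a power series $\mathcal E\in K[[z]]$, with infinite radius of convergence and not a polynomial, such that the expansion of $\Kan$ by the unrestricted function $\mathcal E:K\to K$ is $P$-minimal.
\end{theorem}

Each $P$-minimal structure in these three statements has the same definable sets as some $K_\cF$. It is therefore Hensel minimal and satisfies Corollary~\ref{cor:prep}.

\section{Quasianalyticity and $P$-minimality}\label{sec:criterion}

In this section we prove Theorem~\ref{thm:criterion}. Let $\cC$ be the class generated by the germs of $\cF$. The smooth germs with a definable representative form a class, so every germ of $\cC$ has one.

Three of the implications are short. The implication $(1)\Rightarrow(2)$ is the rationality theorem of \cite[\S4]{CL}. Assume (2), and let $\gamma:\N\to\N$ be definable. Then $\sum_m q^{-\gamma(m)}T^m$ is rational. The denominators of a linear recurrence sequence over $\Q$ grow at most exponentially, which gives (3). Assume (3), and let $F\in\cC_n$ be non-zero. For large $m$, the number $\gamma(m)=\min\{\ord F(x)\mid x\in\pi^m\cO_K^n\}$ is finite and depends definably on $m$. If $\widehat F=0$, Taylor's formula gives $\gamma(m)/m\to\infty$. Hence (4) holds.

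\emph{For the rest of the section, we assume that $\cC$ is quasianalytic.}

\medskip
Let $\cF^*$ be the set of functions $\cO_K^n\to K$ all of whose germs lie in $\cC$. They are definable, by compactness of $\cO_K^n$. Their germs at $0$ form a class, since each operation can be carried out on a small ball and the result extended by zero. So every germ of $\cC$ has a representative in $\cF^*$. A \emph{term} is a composite of constants from $K$, field operations (with $0^{-1}=0$) and members of $\cF^*$.

Let $\KK$ be a sufficiently saturated elementary extension of $K_\cF$. All subfields and subgroups considered below are small. Put
\[\m=\{x\in\KK\mid \ord x>n\text{ for all }n\in\Z\},\qquad V=K+\m.\]
Since $K$ is locally compact, $V$ is a valuation ring with maximal ideal $\m$ and residue field $K$. We write $w$ for its valuation. For a subfield $E$, put $wE=w(E^\times)$ and $\m_E=\m\cap E$. Each germ $F\in\cC_n$ induces a function $\m^n\to F(0)+\m$. The $N$-th powers have finite index in $K^\times$, and $K$ is algebraically closed in $\KK$. Hence $\KK^\times/K^\times$ is a $\Q$-vector space.

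\begin{defn}
A \emph{$\cC$-field} is a field $E$ with $K\subseteq E\subseteq\KK$ such that $F(a)\in E$ for all $F\in\cC_n$ and $a\in\m_E^n$. It is \emph{closed} if $wE$ is divisible. An \emph{embedding} of $E$ is a field embedding $\sigma:E\to\KK$ over $K$ such that $\sigma(\m_E)\subseteq\m$ and $\sigma F(a)=F(\sigma a)$ for all such $F$ and $a$.
\end{defn}

The $\cC$-field $E\{A\}$ generated by $E$ and a set $A$ consists of the values of terms at tuples from $E\cup A$. Embeddings commute with terms and preserve $\cO_\KK$. By the implicit function theorem, every $\cC$-field is henselian for $w$. As the residue characteristic of $w$ is zero, a closed $\cC$-field is algebraically closed in $\KK$, and hence is an elementary subfield \cite{PR}. The image of a closed $\cC$-field under an embedding is again one, and the inverse map is an embedding. In particular, embeddings of closed $\cC$-fields are elementary for the ring language. Our aim is to show that they are elementary for the full language.

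Call $b\in\m^n$ \emph{independent} if $F(b)\neq0$ for all non-zero $F\in\cC_n$. We say that a $\cC$-field $E$ \emph{has charts} if, given finitely many non-zero elements of $E\cap V$, there is an independent tuple $b$ in $\m_E$ such that each of them has the form $b^\alpha U(b)$, with $\alpha\in\N^n$ and $U$ a unit of $\cC_n$. This property passes to unions of chains.

\begin{lem}\label{lem:monomial}
Let $\fM\subseteq\KK^\times$ be a group with $\fM\cap V^\times=K^\times$. Every non-zero element of $K\{\fM\}$ has the form $mU(a)$, where $m\in\fM$, $a$ is a tuple in $\fM\cap\m$, and $U$ is a unit. The field $K\{\fM\}$ has charts. Every homomorphism $\sigma:\fM\to\KK^\times$ that fixes $K^\times$ and maps $\fM\cap\m$ into $\m$ extends to an embedding of $K\{\fM\}$.
\end{lem}

\begin{proof}
We use Perron's lemma \cite{Za,El}: finitely many positive elements of an ordered abelian group lie in a monoid generated by finitely many positive, linearly independent elements of that group. Thus, for a tuple $a$ in $\fM\cap\m$, there is a tuple $b$ in $\fM\cap\m$ with linearly independent values such that each $a_i$ is a monomial in $b$ with coefficient in $K^\times$. Substituting these monomials in a germ $F$ gives a germ $G$ with $F(a)=G(b)$.

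Suppose that $G\neq0$. By Dickson's lemma, the support of $\widehat G$ has finitely many minimal elements $\alpha_0,\dots,\alpha_s$. Let $w(b^{\alpha_0})$ be the least of their values. Apply Perron's lemma to the $b_i$ and the $b^{\alpha_j-\alpha_0}$, $j\geq1$, to obtain a new tuple $b'$. After the corresponding substitution, $\widehat G$ becomes a monomial times a unit. By quasianalyticity, so does $G$. Hence $F(a)=b'^\beta U(b')\neq0$. This also shows that $b$ is independent.

Let $R$ be the set of all $mF(a)$. It is a ring, since in a sum we can factor out the $m$ of smaller value. By the above, its non-zero elements have the form $mU(a)$, so it is a field. If $mU(a)\in\m$, then $m\in\m$, and this element is the value at $(m,a)$ of a germ vanishing at $0$. Hence $R$ is a $\cC$-field, and $R=K\{\fM\}$. One more application of Perron's lemma shows that $R$ has charts.

Finally, if $F(a)=0$, then $G=0$, and so $F(\sigma a)=G(\sigma b)=0$. Therefore $mF(a)\mapsto\sigma(m)F(\sigma a)$ is well defined, and it is an embedding.
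\end{proof}

The next lemma replaces the Noetherian finiteness lemma of \cite{DD}. For a germ $F(X,Y)$, where $Y$ is a single variable, put $F_i(X)=\partial_Y^iF(X,0)/i!$.

\begin{lem}\label{lem:regular}
Let $E$ have charts, $F\in\cC_{m+1}$ and $a\in\m_E^m$. We can write $a=\varphi(b)$, with $b$ in $\m_E$ and $\varphi$ a tuple of germs of $\cC$ vanishing at $0$, so that the following holds. If all $F_i(a)$ are zero, then $F(\varphi(X),Y)=0$. Otherwise $F(\varphi(X),Y)=X^\alpha G(X,Y)$ for some $G$ in $\cC$ with $G(0,Y)\neq0$.
\end{lem}

\begin{proof}
Choose $N$ such that $\widehat F_0,\dots,\widehat F_N$ generate the ideal generated by all the $\widehat F_i$. Suppose that $F_i(a)=0$ for $i\le N$. Write $a=\varphi(b)$ with $b$ independent. Then $F_i\circ\varphi=0$ for $i\le N$. So $F(\varphi(X),Y)$ has zero Taylor series, and is zero.

Otherwise choose $j\le N$ with $w(F_j(a))$ minimal. Take a chart $b$ for the non-zero elements among the coordinates of $a$, the element $F_j(a)$, and the quotients $F_i(a)/F_j(a)$ with $i\le N$. By independence, $F_j\circ\varphi=X^\alpha U$ for a unit $U$, and $X^\alpha$ divides $F_i\circ\varphi$ for $i\le N$. Thus $X^\alpha$ divides the Taylor series of $F(\varphi(X),Y)$, and hence the germ. The quotient $G$ satisfies $G_j=U$.
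\end{proof}

We call $z\in\KK\setminus E$ \emph{immediate} over a $\cC$-field $E$ if $w(z-c)\in wE$ for all $c\in E$. Since $K\subseteq E$, we can then write $z-c=d(1+t)$ with $d\in E^\times$ and $t\in\m$. In particular, the values $w(z-c)$ have no maximum. A \emph{coordinate} of $z$ is an element of $\m$ of the form $(z-c)/d$, with $c\in E$ and $d\in E^\times$.

\begin{lem}\label{lem:immediate}
Let $E$ have charts, and let $z$ be immediate over $E$. Every non-zero element of $E\{z\}$ has the form $eU(a,t)$, where $e\in E^\times$, $a$ is a tuple in $\m_E$, $t$ is a coordinate and $U$ is a unit. The field $E\{z\}$ has charts and has value group $wE$. If $\sigma$ is an embedding of $E$, and $(z'-\sigma c)/\sigma d\in\m$ for every coordinate $(z-c)/d$, then $\sigma$ extends to $E\{z\}$ with $z\mapsto z'$.
\end{lem}

\begin{proof}
Let $t=(z-c)/d$ and $t'=(z-c')/d'$ be coordinates with $w(d')\ge w(d)$. Then $t\in\m_E+(K+\m_E)t'$. So finitely many expressions $eF(a,t)$ can be written with a common coordinate, and these expressions form a ring $R$.

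We show that $F(a,t)$ has the required form unless all $F_i(a)$ vanish, in which case it is zero. By Lemma~\ref{lem:regular}, it suffices to treat $G(b,t)$, where $G(0,Y)$ has finite order $k$. We use induction on $k$. If $k=0$, then $G$ is a unit. If $k\geq1$, let $\theta(X)$ be the solution of $\partial_Y^{k-1}G=0$. Then
\[G(X,\theta(X)+Y)=\sum_{i\le k-2}A_i(X)Y^i+Y^kU(X,Y),\]
with $A_i$ in $\cC$ and $U$ a unit. Write $t-\theta(b)=d(1+t')$, where $d\in\m_E$ and $t'$ is a coordinate. Let $e$ have least value among $d^k$ and the $A_i(b)d^i$. Their quotients by $e$ lie in $K+\m_E$. Hence $G(b,t)=eG'(b',t')$, where $b'$ is a tuple in $\m_E$ and
\[G'(0,Y)=\sum_{i\le k-2}\lambda_i(1+Y)^i+\lambda_k(1+Y)^k\]
with $\lambda_i\in K$ not all zero. As a polynomial in $W=1+Y$, this has no term in $W^{k-1}$, so it is not a multiple of $(W-1)^k$. Its order at $Y=0$ is therefore less than $k$, and the induction applies.

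As in Lemma~\ref{lem:monomial}, it follows that $R$ is a $\cC$-field. So $R=E\{z\}$ and $wR=wE$. If $b$ is an independent tuple in $\m_E$, then $(b,t)$ is independent too. Indeed, $F(b,t)=0$ forces $F_i(b)=0$ for all $i$, and hence $F=0$. Applying the charts of $E$ to the elements $e$ and $a$ now gives charts for $R$.

Every step above rewrites an expression by means of identities between germs, identities in $E$, and affine relations over $E$ between coordinates. These persist when we apply $\sigma$ to the elements of $E$ and replace $z$ by $z'$. So this replacement sends expressions with value zero to expressions with value zero, and it defines the required embedding.
\end{proof}

Let $E$ be closed. The map $E^\times/K^\times\to wE$ of $\Q$-vector spaces has a section. This gives a group $\fM\subseteq E^\times$ as in Lemma~\ref{lem:monomial}, with $w(\fM)=wE$. We can then write $E$ as the union of a well-ordered continuous chain
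\begin{equation}\label{eq:tower}
E_0=K\{\fM\},\qquad E_{i+1}=E_i\{z_i\},\qquad z_i\in E\setminus E_i.
\end{equation}
All the $E_i$ have value group $wE$. So they are closed, and $z_i$ is immediate over $E_i$. By the preceding lemmas, \emph{every closed $\cC$-field has charts}.

To adjoin an element with a new value, we move it to the bottom of this chain. Part (c) of the next lemma makes this possible.

\begin{lem}\label{lem:value}
Let $E$ be closed, and let $y\in\KK^\times$ satisfy $w(y)\notin wE$.
\begin{enumerate}
\item[(a)] Let $\sigma$ be an embedding of $E$, and $y'\in\KK^\times$. Suppose that, for all $d\in E^\times$, $y/d\in\m$ implies $y'/\sigma d\in\m$, and $d/y\in\m$ implies $\sigma d/y'\in\m$. Then $\sigma$ extends to $E\{y\}$ with $y\mapsto y'$.
\item[(b)] $E\{y\}$ has charts, and its value group is $wE+\Z w(y)$.
\item[(c)] If $z$ is immediate over $E$ and $h\in E\{y\}$, then $w(z-c)>w(z-h)$ for some $c\in E$.
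\end{enumerate}
\end{lem}

\begin{proof}
We begin with the last part.

\begin{claim}\label{claim:tele}
If (a) and (b) hold for $E$ and $y$, then so does (c).
\end{claim}

Suppose first that $wE$ has elements on both sides of $w(y)$. Let $S$ be the set of all $u\in\KK$ such that $w(z-u)>w(z-c)$ for every $c\in E$. Then $S\cap E=\emptyset$. If (c) fails for $h$, then $h\in S$, because the $w(z-c)$ have no maximum. Note that $u\in S$ if and only if $(u-c')/(c'-c)\in\m$ for all $c,c'\in E$ with $w(z-c')>w(z-c)$. So embeddings over $E$ preserve membership of $S$.

Write $h=\tau(y)$, where $\tau$ is a term with parameters in $E$. Let $A$ be the set of $y'$ that satisfy the hypothesis of (a) for $\sigma=\mathrm{id}$. By (a), $\tau(A)\subseteq S$. Since $\pi y\in A$, the element $g=\tau(\pi y)-\tau(y)$ satisfies $w(g)>w(z-c)$ for all $c\in E$. By (b), we have $|g|=|ey^j|$ for some $e\in E$ and $j\in\Z$. By (a) again,
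\begin{equation}\label{eq:step}
|\tau(\pi Y)-\tau(Y)|=|eY^j|
\end{equation}
for all $Y\in A$. By saturation, \eqref{eq:step} holds whenever $\ord d_1\le\ord Y\le\ord d_2$, for some $d_1,d_2\in E^\times$ with $w(d_1)<w(y)<w(d_2)$.

Put $d=d_2$ if $j\geq0$, and $d=d_1$ otherwise. Then $|\tau(\pi Y)-\tau(Y)|\le|g|$ whenever $\ord Y$ lies between $\ord y$ and $\ord d$. This implies that there is $y'$ with
\[\ord y'=\ord y\qquad\text{and}\qquad|\tau(d)-\tau(y')|\le|g|.\]
Indeed, this implication is a first-order statement about $y,d,g$ and the parameters of $\tau$. It holds in $K$, where one takes $y'\in\pi^\Z d$ and applies the ultrametric inequality to a telescoping sum. Now $y'\in A$, so $\tau(y')\in S$, and hence $\tau(d)\in S$. This is impossible, since $\tau(d)\in E$.

In the remaining case we may assume, after inverting $y$, that $w(y)>wE$. The elements $ey^jF(a,dy)$, with $e,d\in E$, $j\in\Z$ and $a$ in $\m_E$, form a ring $R$. If such an element is non-zero, then some $F_i(a)$ is non-zero, by Lemma~\ref{lem:regular}. Factoring out the first non-zero term $F_i(a)(dy)^i$ puts the element in the form
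\[e'y^{j'}\bigl(1+d'y\,F'(a,dy)\bigr).\]
It follows as before that $R$ is a $\cC$-field, so $R=E\{y\}$. This form also shows that either $w(h)<wE$, or $w(h-c)>wE$ for some $c\in E$. In both cases $w(z-h)\le w(z-c)$ for some $c\in E$. Passing to a better approximation of $z$ proves the claim.

\medskip
We now prove (a) and (b) for the fields $E_i$ of \eqref{eq:tower}, by induction on $i$. For $E_0$, apply Lemma~\ref{lem:monomial} to the group $\fM y^\Z$. The hypothesis of (a) suffices here because $\fM/K^\times$ is divisible. At limit stages we take unions, since the extensions are unique.

Suppose that (a) and (b) hold for $E_i$, and put $z=z_i$. By Claim~\ref{claim:tele}, for each $h\in E_i\{y\}$ there is $c\in E_i$ with
\begin{equation}\label{eq:split}
z-h=(z-c)+(c-h),\qquad w(z-c)>w(c-h).
\end{equation}
So $z$ is immediate over $E_i\{y\}$, and Lemma~\ref{lem:immediate} gives (b) for $E_{i+1}$.

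Let $\sigma$ and $y'$ be as in (a) for $E_{i+1}$, and let $\sigma'$ be the corresponding embedding of $E_i\{y\}$. Let $(z-h)/d$ be a coordinate of $z$ over $E_i\{y\}$. Choose $c$ as in \eqref{eq:split}, and $e\in E_i$ with $w(e)=w(z-c)$. Then
\[\frac{\sigma z-\sigma'h}{\sigma'd}=\sigma\Bigl(\frac{z-c}{e}\Bigr)\,\sigma'\Bigl(\frac ed\Bigr)+\sigma'\Bigl(\frac{c-h}{d}\Bigr)\in\m.\]
By Lemma~\ref{lem:immediate}, $\sigma'$ extends to $E_{i+1}\{y\}$ with $z\mapsto\sigma z$. This extension agrees with $\sigma$ on $E_i$ and on $z$, and hence on $E_{i+1}$.
\end{proof}

\begin{prop}\label{prop:extend}
Let $\sigma$ be an embedding of a closed $\cC$-field $E$. Suppose that $\sigma\cup\{y\mapsto y'\}$ is elementary for the ring language. Then it extends to an embedding of a closed $\cC$-field. Consequently, embeddings of closed $\cC$-fields are elementary for the full language.
\end{prop}

\begin{proof}
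We may assume that $y\notin E$. If $y$ is immediate over $E$, use Lemma~\ref{lem:immediate}. Otherwise we may translate $y$ by an element of $E$, so that $w(y)\notin wE$. For $N\geq1$, choose $y_N$ with $y_N^N\in K^\times y$, and extend the given ring-elementary map to all the $y_N$. Lemma~\ref{lem:value} gives an embedding of each $E\{y_N\}$. Since $y_N\in K^\times y_{NN'}^{N'}$, these fields form a directed family and the embeddings are compatible. The union has value group $wE+\Q w(y)$, so it is closed.

By saturation, the embeddings of closed $\cC$-fields therefore form a back-and-forth system. They preserve atomic formulas, so they are elementary.
\end{proof}

The following is the preparation property that defines Hensel minimality in \cite[\S2.2]{CHRV}, with no restriction on the number of parameters $\rv_\lambda(b_i)$. In particular, it gives $1$-h-minimality. For non-zero $\lambda\in\cO_\KK$, put $\rv_\lambda(x)=x(1+\pi\lambda\cO_\KK)$.

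\begin{prop}\label{prop:hensel}
Let $X\subseteq\KK$ be definable over a finite set $A\subseteq\KK$ and finitely many classes $\rv_\lambda(b_i)$. There are a finite $A$-definable set $C$ and $m\in\N$ such that membership of $y$ in $X$ depends only on $(\rv_{\pi^m\lambda}(y-c))_{c\in C}$.
\end{prop}

\begin{proof}
Write $g\approx g'$ if $g'\in g(1+\lambda\m)$. Call an embedding $\sigma$ \emph{close} if $\sigma g\approx g$ for all $g$ in its domain. If $U$ is a unit, and $a,a'$ are tuples in $\m$ with $a_i\approx a_i'$, then $U(a)\approx U(a')$, since divided differences take values in $V$.

Let $\sigma$ be a close embedding of a closed $\cC$-field $E$, and suppose that
\begin{equation}\label{eq:close}
y'-\sigma c\approx y-c\qquad\text{for all }c\in E.
\end{equation}
We claim that $\sigma$ extends to a close embedding of a closed $\cC$-field, with $y\mapsto y'$. For immediate $y$, this follows from Lemma~\ref{lem:immediate} and the form $eU(a,t)$. That argument only needs $E$ to have charts. Otherwise we may assume that $w(y)\notin wE$. Take $y_N$ as in the previous proof, and send it to $y_N(y'/y)^{1/N}$, using the unique root in $1+\lambda\m$. Lemma~\ref{lem:value} gives compatible embeddings of the $E\{y_N\}$. They are close on $E_0\{y_N\}$, by Lemma~\ref{lem:monomial}. If one is close on $E_i\{y_N\}$, then \eqref{eq:split} gives $\sigma z_i-\sigma h\approx z_i-h$ for all $h$ in that field. By the immediate case, it is close on $E_{i+1}\{y_N\}$. This proves the claim.

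For every $y$ there is some $y'$ satisfying \eqref{eq:close}. Indeed, the type-definable sets $\sigma c+(y-c)(1+\lambda\m)$ are nested because $\sigma$ is close, and $\KK$ is saturated.

Now let $E$ be the definable closure of $A$. It is a $\cC$-field. It is closed, since $N$-th roots can be chosen semi-algebraically. Suppose that $y'-c\approx y-c$ for all $c\in E$. By the above, there is a close embedding over $E$ of a closed $\cC$-field containing $y$, $\lambda$ and the $b_i$, which sends $y$ to $y'$. It is elementary and fixes each $\rv_\lambda(b_i)$. Hence $y\in X$ if and only if $y'\in X$. The proposition follows by compactness.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:criterion}]
Let $E$ be the definable closure of any small set. As just noted, it is a closed $\cC$-field. By Proposition~\ref{prop:extend}, two elements with the same ring type over $E$ have the same type over $E$. By compactness, every $E$-definable subset of $\KK$ is definable over $E$ in the ring language. This proves $P$-minimality. If such a set is non-empty, it has a point in $E$, since $E$ is an elementary subfield. By compactness again, there are definable Skolem functions. Hensel minimality is Proposition~\ref{prop:hensel}.
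\end{proof}

\section{Generic functions and entire functions}\label{sec:generic}

We now construct quasianalytic classes by adding one germ at a time. We first need a description of the class generated by a set of germs $\cG$. Call a germ in the variables $(X,Y)$ \emph{basic} if it is a polynomial, or has the form
\[Y_j-\Delta^\alpha G(Y_{i_1},Y_{i_2},\dots)+\Delta^\alpha G(0),\qquad G\in\cG.\]

\begin{lem}\label{lem:normal}
Every germ $F$ in the class generated by $\cG$ equals $F(0)+Y_1(X)$, where $Y(X)$ is the solution of a regular tuple of basic germs.
\end{lem}

\begin{proof}
Let $\mathcal D$ be the collection of germs of this form. It contains the polynomials and the $\Delta^\alpha G$ for $G\in\cG$. It is closed under composition, since joining the corresponding tuples gives a block triangular Jacobian. In particular, it is closed under sums and products.

Let $\mathbf G(X,Y)$ be a regular tuple in $\mathcal D$. Its components are among those of the solution $Y'(X,Y)$ of a regular basic tuple. Add the equations stating that these components of $Y'$ vanish. The result is a basic tuple that is regular in $(Y,Y')$. So $\mathcal D$ is closed under solutions, and hence under inverses of units.

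It remains to treat divided differences of order one. Let $Y(X)$ solve a regular basic tuple $\mathbf G$, and let $X'$ differ from $X$ in the $i$-th variable only. Expand $\mathbf G(X',Y(X'))-\mathbf G(X,Y(X))=0$ by changing one argument at a time. This gives $A+B\,\Delta^{e_i}Y=0$, where $B(0)=\partial\mathbf G/\partial Y(0)$. The entries of $A$ and $B$ are sums of polynomials and of divided differences of members of $\cG$, evaluated at components of $X,X',Y(X),Y(X')$. They lie in $\mathcal D$, and so does $\Delta^{e_i}Y$, by Cramer's rule.
\end{proof}

\begin{defn}\label{def:lacunary}
A smooth germ $H$ in the variables $Z=(Z_1,\dots,Z_d)$ is \emph{lacunary over $\cG$} if the following holds for every finite $\cG_0\subseteq\cG$, every non-zero linear form $\ell\in\Z[Z]$ and every $Q\in\Z[Z]$. For arbitrarily large integers $M$ of the form $k!$, there are $T\in K$ and a real number $B\geq2$ such that $|T|\geq B^{M^2}$, and all Taylor coefficients of degree at most $M^2$ of $H-T\ell^MQ$, and of the members of $\cG_0$, have absolute value at most $B$.
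\end{defn}

\begin{prop}\label{prop:lacunary}
If $\cG$ generates a quasianalytic class and $H$ is lacunary over $\cG$, then $\cG\cup\{H\}$ generates a quasianalytic class.
\end{prop}

\begin{proof}
Let $F(X_1,\dots,X_n)$ be a germ of the larger class with $\widehat F=0$. By Lemma~\ref{lem:normal}, $F=Y_1(X)$, where $Y=(Y_1,\dots,Y_N)$ solves a regular basic tuple $\mathbf G$. Let $\cG_0$ be the set of members of $\cG$ occurring in $\mathbf G$, and let $m$ bound the orders of the divided differences that occur.

For $h\in K[[Z]]$ of order $o(h)\geq m+2$, let $\mathbf G^h$ be the formal tuple obtained from $\widehat{\mathbf G}$ by replacing $\widehat H$ with $\widehat H+h$. Its linear part does not depend on $h$, so it has a unique formal solution $Y^h(X)$. Each coefficient of $Y^h$ is a polynomial in finitely many coefficients of $h$, over the countable field $k_0$ generated by the coefficients of $\widehat{\mathbf G}$.

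\begin{claim}\label{claim:formal}
There is $r\geq m+2$ such that $Y_1^h=0$ whenever $o(h)\geq r$.
\end{claim}

\emph{Reduction to one variable.} Choose $\xi\in\cO_K^n$ algebraically independent over $k_0$, and let $x$ be a single variable. It suffices to show that $Y_1^h(x\xi)=0$ when $o(h)$ is large. This gives $Y_1^h=0$ for $h$ with rational coefficients, and then for all $h$ by polynomial dependence. From now on we substitute $X=x\xi$.

Put $y=Y^0(x\xi)\in K[[x]]^N$. Let $\Lambda$ be the linear subspace defined by those equations $Y_i=Y_j$ and $Y_i=0$ which $y$ satisfies. They include $Y_1=0$. Restrict $\mathbf G^h$ to $\Lambda$. We can select $\dim\Lambda$ of its components that form a regular tuple $\mathbf A^h$ on $\Lambda$. Let $\mathbf B^h$ consist of the other components, and let $y^h$ be the solution of $\mathbf A^h$. Then
\begin{equation}\label{eq:near}
y^h\equiv y\pmod{x^{o(h)-m}}.
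\end{equation}
It suffices to show that $\mathbf B^h(y^h)=0$ for large $o(h)$, since then $Y^h(x\xi)=y^h$ lies in $\Lambda$.

Let $z_1,z_2,\dots$ be the finitely many distinct non-zero linear maps $\Lambda\to K^d$ whose components are among the $Y_j$. The points $z_i(y)$ are distinct and non-zero. Put
\[s_{i,\beta}=\partial^\beta h(z_i(Y)),\qquad|\beta|\le m.\]
Apply \eqref{eq:rec} repeatedly to pairs of arguments that differ on $\Lambda$, and use that $\partial^\beta h(0)=0$. This gives $\mathbf G^h=\mathbf G^0+L(Y)s$ on $\Lambda$, where $L$ is a matrix of rational functions that is defined at $y$ and does not depend on $h$.

Now regard $s$ as a tuple of variables. By the analytic implicit function theorem over $K((x))$, the selected components of $\mathbf G^0+L(Y)s$ have a unique zero $Y(s)$ near $y$, for small $s$. Substituting it in the other components gives convergent power series in $s$ over $K((x))$, without constant term. Let $s^h$ be the value of $s$ at $Y=y^h$. For large $o(h)$ we have $y^h=Y(s^h)$ by \eqref{eq:near}, so the values of these series at $s^h$ are the components of $\mathbf B^h(y^h)$. It remains to show that the series are zero.

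\emph{Choice of a perturbation.} Suppose that one of them, $\Phi=\sum_\nu\Phi_\nu s^\nu$, is not zero. Choose an integral linear form $\ell$ that vanishes at none of the $z_i(y)$, and write
\[\ell(z_i(y))=x^{e_i}\pi^{n_i}u_i,\qquad e_i\geq1,\quad n_i\in\Z,\quad u_i\in K[[x]],\quad u_i(0)\in\cO_K^\times.\]
Put $e(\nu)=\sum e_i\nu_{i,\beta}$ and $n(\nu)=\sum n_i\nu_{i,\beta}$. Let $(e_*,-\delta,n_*)$ be the lexicographic minimum of $(e(\nu),-|\nu|,n(\nu))$ over the $\nu$ with $\Phi_\nu\neq0$. Then $\delta\geq1$. The terms that attain this minimum form a non-zero polynomial $\Psi(s)$.

For $Q\in\Z[Z]$, put $s(Q)=(\partial^\beta Q(z_i(y)))_{i,\beta}$. These vectors form an additive group, which spans the whole space over $K((x))$ by Hermite interpolation. It is therefore Zariski dense. Fix $Q$ and $j\in\Z$ such that $x^j$ has a non-zero coefficient in $\Psi(s(Q))$.

Take $M,T,B$ as in Definition~\ref{def:lacunary}, with $M$ large, and put $h=-T\ell^MQ$. We estimate in two ways the coefficient $\kappa$ of $x^{e_*M+j}$ in $\Phi(s^h)$. The letter $c$ denotes various constants that do not depend on $M,T,B$.

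\emph{Upper bound.} The coefficients of $\mathbf G^h$ of degree at most $M^2-m$ are bounded by $cB$. Solving $\mathbf A^h=0$ recursively shows, for $1\le i\le M^2-m$, that the coefficients of $x^i$ in $y^h$ are bounded by $(cB)^{2i-1}$. Those in $\mathbf B^h(y^h)$ are then bounded by $(cB)^{2i}$. Hence
\begin{equation}\label{eq:upper}
|\kappa|\le B^{cM}.
\end{equation}

\emph{Lower bound.} We have $\partial^\beta(\ell^MQ)=\ell^MR_\beta(M,Z)$, where $R_\beta\in\Z[M,Z,1/\ell]$ and $R_\beta(0,Z)=\partial^\beta Q$. By \eqref{eq:near},
\[s^h_{i,\beta}=-Tx^{e_iM}\pi^{n_iM}\bigl(u_i^MR_\beta(M,z_i(y))+O(x^{M-c})\bigr).\]
Since $\Phi$ converges, $\Phi_\nu$ has order at least $-c|\nu|$ in $x$. A term of $\Phi(s^h)$ with $e(\nu)>e_*$ therefore has order at least $(e_*+1)(M-c)$, and does not contribute to $\kappa$. Neither do the errors $O(x^{M-c})$. We are left with the finite sum
\[\kappa=\sum_{e(\nu)=e_*}(-T)^{|\nu|}\pi^{n(\nu)M}\kappa_\nu(M),\]
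where $\kappa_\nu(M)$ is the coefficient of $x^j$ in $\Phi_\nu\prod_{i,\beta}\bigl(u_i^MR_\beta(M,z_i(y))\bigr)^{\nu_{i,\beta}}$.

As $M=k!$ grows, $M$ tends to $0$ in $\Z_p$, and $u_i^M$ tends to $1$ coefficientwise. So $\kappa_\nu(M)$ tends to the coefficient of $x^j$ in $\Phi_\nu s(Q)^\nu$. For large $M$, the terms of $\Psi$ thus contribute an element of absolute value $c_0|T|^\delta q^{-n_*M}$, with a fixed $c_0>0$. The other terms with $|\nu|=\delta$ are smaller, because $n(\nu)>n_*$. The terms with $|\nu|<\delta$ are smaller, because $|T|\geq2^{M^2}$. Hence $|\kappa|\geq B^{M^2-cM}$. This contradicts \eqref{eq:upper}, and proves the claim.

\medskip
We now pass from the formal identity to the germ $F$. For $X$ near $0$, form the list consisting of $r$ copies of $0$ and $m+1$ copies of each $Y_i(X)$. Let $D$ be its length. Let $P_X(Z)$ be the Newton interpolation polynomial of $H$, of degree less than $D$ in each variable, with this list of nodes in each variable. Its coefficients are polynomials in the nodes and in divided differences of $H$, so they are continuous in $X$. The divided differences of $P_X$ and $H$ agree on all sublists of nodes. This is clear for distinct nodes, and follows in general by continuity. In particular,
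\[P_X(Z)=P_0(Z)+\sum_{|\beta|\geq r}v_\beta(X)Z^\beta,\]
where the sum is finite, $v_\beta(X)\to0$ as $X\to0$, and $P_0-\widehat H$ has order at least $r$.

Replace $H$ in $\mathbf G$ by $P_0+\sum W_\beta Z^\beta$, with new parameters $W_\beta$. The result is a regular tuple in the class generated by $\cG$. Let $\widetilde Y(X,W)$ be its solution. By uniqueness of solutions, $Y(X)=\widetilde Y(X,v(X))$ near $0$. The Taylor series of $\widetilde Y_1$ is $Y_1^h\in K[W][[X]]$, for $h=P_0-\widehat H+\sum W_\beta Z^\beta$. It is zero by Claim~\ref{claim:formal}. As the class generated by $\cG$ is quasianalytic, $\widetilde Y_1=0$. Hence $F=0$.
\end{proof}

A generic function is lacunary at every point. The reason is particular to totally disconnected fields: one can change the derivatives of high order by a locally constant function, while hardly changing those of lower order.

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
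Let $\cG$ be the set of germs of $\cF$. It generates a quasianalytic class, by Theorem~\ref{thm:criterion}. Choose numbers $B_M\geq2$ such that, for each germ in $\cG$ and all large $M$, the coefficients of degree at most $M^2$ are bounded by $B_M$. For analytic germs, $B_M\geq2^{M^3}$ suffices. For the countably many other functions, use compactness and a diagonal argument.

Fix a ball $D\subseteq\cO_K^d$, polynomials $\ell,Q$ as in Definition~\ref{def:lacunary}, and an integer $M_0$. Let $\mathcal U$ be the set of $f\in C^\infty(\cO_K^d)$ with the following property. There are $M=k!\geq M_0$, $B\geq B_M$ and $T\in K$ with $|T|\geq B^{M^2}$, such that for every $a\in\cO_K^d$ the coefficients of degree at most $M^2$ of
\[\widehat{f_a}-\mathbf 1_D(a)\,T\ell^MQ\]
are bounded by $B$. The set $\mathcal U$ is open.

To see that it is dense, fix $f_0$ and an order $R$. Choose $M=k!>\max(R,M_0)$. Choose $B\geq B_M$ that bounds the Taylor coefficients of $f_0$ of degree at most $M^2$ at all points, and then $T$ with $|T|\geq B^{M^2}$. Partition $D$ into balls of radius $\varepsilon$, and choose a centre $c$ in each. Define $\varphi(x)=T(\ell^MQ)(x-c)$ on the ball with centre $c$, and $\varphi=0$ outside $D$. For $a\in D$, the coefficients of $\widehat{\varphi_a}-T\ell^MQ$ are bounded by $|T|\varepsilon$. So $f_0+\varphi\in\mathcal U$ for small $\varepsilon$. The Gauss norm of $\varphi$ on each ball is at most $|T|\varepsilon^M$. By Lemma~\ref{lem:estimate}, its divided differences of order at most $R$ tend uniformly to $0$ with $\varepsilon$. This proves density.

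The intersection of the countably many sets $\mathcal U$ is comeagre. Let $f$ belong to it, and let $a_1,\dots,a_s$ be distinct points. Taking a ball $D$ that contains $a_s$ and no other $a_i$, we see that $f_{a_s}$ is lacunary over $\cG\cup\{f_{a_1},\dots,f_{a_{s-1}}\}$. By Proposition~\ref{prop:lacunary} and induction, $\cG$ and any finitely many germs of $f$ generate a quasianalytic class. The union of these classes is quasianalytic, so Theorem~\ref{thm:criterion} applies.

Finally, take $\ell=Z_1$ and $Q=1$. At each point, the coefficient of $Z_1^M$ has absolute value at least $2^{M^2}$ for infinitely many $M$. So the Taylor series diverges.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:largest}]
Let $\mathcal R$ be the comeagre set given by Theorem~\ref{thm:generic} for $\Kan$. For smooth $g$, Baire's theorem gives $f_1\in\mathcal R\cap(\mathcal R+g)$. Put $f_2=f_1-g$.

Let $A\subseteq\cO_K^d$ be closed and non-empty. Define $g(x)=\pi^{n^2}$ if $x$ has distance $q^{-n}$ from $A$, and $g=0$ on $A$. By Lemma~\ref{lem:estimate}, $g$ is smooth, and its zero set is $A$. For $A=\{0\}$, the functions $f_1$ and $f_2$ together define $n\mapsto n^2$ on $\N$, and hence multiplication. No $P$-minimal structure can define both, since $\{x\mid\ord x\text{ is a square}\}$ is not semi-algebraic.
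\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entire}]
Take $d=1$. List the pairs $(\ell_i,Q_i)$ of Definition~\ref{def:lacunary} so that each occurs infinitely often. Choose factorials $M_i$ with $M_{i+1}>M_i^2$. Recursively, choose $B_i\geq2^{M_i^3}$ with $B_i\geq|T_j|$ for all $j<i$, and then $T_i\in K$ with $|T_i|\geq B_i^{M_i^2}$. Every smooth germ with Taylor series $\sum_iT_i\ell_i^{M_i}Q_i$ is lacunary over the analytic germs.

Proposition~\ref{prop:carleman} gives an entire function $\mathcal E$ such that $H(x)=\mathcal E(1/x)$ extends to a smooth function on $\cO_K$, with this Taylor series at $0$. All other germs of $H$ are analytic. By Proposition~\ref{prop:lacunary} and Theorem~\ref{thm:criterion}, $(\Kan,H)$ is $P$-minimal. It has the same definable sets as $(\Kan,\mathcal E)$. The function $\mathcal E$ is bounded on $K$ and not constant, so it is not a polynomial.
\end{proof}

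\appendix
\section{Constructing smooth functions}

The \emph{grid} of a tuple of arguments of $\Delta^\alpha\varphi$ is the set of points obtained by choosing one argument for each variable.

\begin{lem}\label{lem:estimate}
Let $\rho$ be either a constant in $q^\Z$ or the distance to a non-empty closed subset of $\cO_K^d$. Let $\varphi:\cO_K^d\to K$ vanish where $\rho=0$. Suppose that on each ball $|x-a|\le\rho(a)/q$ with $\rho(a)>0$, the function $\varphi$ is given by a convergent power series of Gauss norm at most $C\rho(a)^N$. Then for $|\alpha|<N$, the function $\Delta^\alpha\varphi$ extends continuously, and
\[|\Delta^\alpha\varphi|\le Cq^{|\alpha|}\rho_*^{N-|\alpha|},\]
where $\rho_*$ is the maximum of $\rho$ on the grid.
\end{lem}

\begin{proof}
We use induction on $|\alpha|$, and first prove the bound for distinct arguments. We may assume that $\rho_*=\rho(a)>0$, with $a$ in the grid. If the grid lies in the ball $|x-a|\le\rho_*/q$, the bound follows from the power series. Otherwise two arguments of some variable are at distance at least $\rho_*$, and it follows from \eqref{eq:rec}.

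It remains to see that $\Delta^\alpha\varphi$ has a limit at every tuple. If the grid has more than one point, use \eqref{eq:rec}. If it is a single point $a$, use the power series when $\rho(a)>0$, and the bound when $\rho(a)=0$.
\end{proof}

The last result is proved in the manner of Carleman's approximation theorem.

\begin{prop}\label{prop:carleman}
For every formal series $\sum_jh_jx^j\in K[[x]]$, there is an entire function $\mathcal E\in K[[z]]$ such that $\mathcal E(1/x)$ extends to a smooth function on $\cO_K$ with this Taylor series at $0$.
\end{prop}

\begin{proof}
For $n\geq1$, let $\Omega_n$ be the union of the discs $|z-a|\le|a|/q$ in an algebraic closure of $K$, where $a\in K$ and $|a|=q^n$. Put $\varphi_n(z)=\sum_{j<N(n)}h_jz^{-j}$, where $N(n)\to\infty$ so slowly that $|h_j|\le q^n$ for $j<N(n)$.

Recursively, define
\[P_n(z)=(\pi^nz)^{(q-1)p^s}\bigl(\varphi_n(z)-P_1(z)-\dots-P_{n-1}(z)\bigr),\]
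with $s=s(n)$ large. As $s\to\infty$, the first factor tends to $1$ uniformly on $\Omega_n$. Moreover, $P_n$ becomes a polynomial, and it tends to $0$ uniformly on $|z|\le q^{n-1}$. So we can arrange that
\[|P_n|\le q^{-n^2}\ \text{ on }|z|\le q^{n-1},\qquad|P_1+\dots+P_n-\varphi_n|\le q^{-n^2}\ \text{ on }\Omega_n.\]
Then $\mathcal E=\sum_nP_n$ is entire, and $|\mathcal E-\varphi_n|\le q^{-n^2}$ on $\Omega_n$.

It follows that for every $N$ there is $C_N$ such that $\mathcal E(1/x)-\sum_{j<N}h_jx^j$ has Gauss norm at most $C_N|a|^N$ on each disc $|x-a|\le|a|/q$ with $a\in\cO_K\setminus\{0\}$. Now apply Lemma~\ref{lem:estimate} with $\rho(x)=|x|$, for every $N$.
\end{proof}

\end{document}
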